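\documentclass{amsart}
\usepackage{amssymb}

\title[Symbolic extensions below H\"older regularity]{Symbolic extensions and homoclinic classes below H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\La}{\Lambda}
\newcommand{\mundo}{\operatorname{Diff}^1(M)}
\newcommand{\Do}{\mathcal D^{\omega}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ST}{\mathcal T}
\newcommand{\wa}{\mathbf a}
\newcommand{\wb}{\mathbf b}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension $d\geq2$. Arbieto, Armijo, Catalan and Senos showed that a homoclinic class of a $C^1$-generic diffeomorphism of $M$ has a good dominated splitting or has no symbolic extension. We show that the two cases exclude each other, also for non-isolated classes, and we find the exact regularity at which the second one disappears: it occurs for $C^{1,\omega}$ diffeomorphisms whenever the modulus $\omega$ is not H\"older. If $\omega$ is moreover Dini, there is a global dichotomy: a generic $C^{1,\omega}$ diffeomorphism is far from homoclinic tangencies or has no symbolic extension. We also compute the tail entropy of a $C^1$-generic diffeomorphism.
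\end{abstract}

\maketitle

\section{Introduction}

An expansive homeomorphism can be coded with finitely many symbols, and much less than expansiveness is needed for this. Consider the points whose orbit stays $\eps$-close to the orbit of $x$, and let $h^*(f,\eps)$ be the supremum over $x$ of the topological entropy of this set. The system is \emph{$h$-expansive} if $h^*(f,\eps)=0$ for some $\eps>0$, and its \emph{tail entropy} is $h^*(f)=\lim_{\eps\to0}h^*(f,\eps)$. A \emph{symbolic extension} of $f$ is a subshift on a finite alphabet having $f$ as a topological factor. It is \emph{principal} if the factor map preserves the entropy of every invariant measure. A principal symbolic extension exists exactly when $h^*(f)=0$, see \cite{BFF,BD}.

Such extensions have two known sources. One is domination. Partially hyperbolic sets whose center splits into one-dimensional bundles are $h$-expansive \cite{DFPV}, and so are diffeomorphisms that are $C^1$-far from homoclinic tangencies \cite{LVY}. The other is smoothness. Luo and Yang \cite{LY} recently proved that every $C^{1,\alpha}$ map, $\alpha>0$, has a symbolic extension, which settles a conjecture of Downarowicz and Newhouse.

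In the opposite direction, Downarowicz and Newhouse \cite{DN} showed that $C^1$-generic non-Anosov area-preserving surface diffeomorphisms have no symbolic extension. Other $C^1$ results of this kind are in \cite{A,DF,CT,BCF}. Arbieto, Armijo, Catalan and Senos \cite{AACS} treated arbitrary homoclinic classes. Say that a class has a \emph{good decomposition} if it has a dominated splitting of every index between the smallest and the largest stable dimension of its periodic points. Their main theorem says that, $C^1$-generically, a class without a good decomposition has no symbolic extension. They obtained the converse for isolated classes.

This leaves three questions: whether the converse holds for every class, what happens between $C^1$ and $C^{1,\alpha}$, and whether there is a dichotomy for the whole diffeomorphism. We answer the first two, and the third in a range of topologies. Throughout, $M$ is a closed connected manifold of dimension $d\ge2$.

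\begin{definition}
A \emph{modulus} is a positive, non-decreasing, concave function $\omega$ on $(0,\infty)$. It is \emph{H\"older} if $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$, and \emph{Dini} if $\int_0^1\omega(t)\,dt/t<\infty$. A diffeomorphism is $C^{1,\omega}$ if its derivative has modulus of continuity $O(\omega)$. We denote by $\Do$ the closure of the $C^\infty$ diffeomorphisms among the $C^{1,\omega}$ ones, with the $C^{1,\omega}$ topology.
\end{definition}

The constant modulus gives $\Do=\mundo$. A modulus equal to $|\log t|^{-2}$ near $0$ is Dini and not H\"older.

\begin{theorem}\label{main}
For $f$ in a residual subset of $\mundo$, each homoclinic class $H=H(p,f)$ satisfies exactly one of the following.
\begin{itemize}
\item[a)] There is a dominated splitting $T_HM=E^s\oplus E_1\oplus\dots\oplus E_k\oplus E^u$, with $E^s$ contracted, $E^u$ expanded (either may be trivial) and $\dim E_i=1$. For every $g$ close to $f$, the restriction $g|_{H(p_g,g)}$ is $h$-expansive, and so has a principal symbolic extension.
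\item[b)] $f|_H$ has no symbolic extension. Moreover, $H$ contains a periodic point $q$ such that, for every non-H\"older modulus $\omega$, every $C^1$-neighborhood of $f$ contains maps $g\in\Do$ for which $g|_{H(q_g,g)}$ has no symbolic extension. If $\omega$ is Dini, or if $H$ has periodic points of different indices, these $g$ are residual in a non-empty open subset of $\Do$.
\end{itemize}
Case a) holds if, and only if, $H$ has a good decomposition.
\end{theorem}

By \cite{LY}, the range of moduli in b) cannot be enlarged. The passage from a good decomposition to a) only requires putting together results of Wang \cite{W} and of Bonatti, Crovisier, D\'iaz and Gourmelon \cite{BCDG}, as was done for another purpose in \cite{CCGWY}. The new work concerns b). It gives the next two theorems, which make no use of $C^1$-genericity.

\begin{theorem}\label{tang}
Let $\omega$ be a non-H\"older modulus.
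\begin{itemize}
\item[i)] If a saddle $p$ of $f\in\Do$ has a homoclinic tangency, then $f$ is a limit in $\Do$ of maps $g$ such that $g|_{H(p_g,g)}$ has no symbolic extension.
\item[ii)] For generic $f\in\Do$ and every saddle $p$ of $f$, either $p_g$ has no homoclinic tangency for any $g\in\Do$ close to $f$, or $f|_{H(p,f)}$ has no symbolic extension.
\end{itemize}
\end{theorem}

For constant $\omega$ this is close to the arguments of \cite{DN,AACS}. We say that $f$ is \emph{far from tangencies} in $\Do$ if no map in some $\Do$-neighborhood of $f$ has a homoclinic tangency.

\begin{theorem}\label{dini}
Let $\omega$ be Dini and not H\"older. For generic $f\in\Do$, either $f$ is far from tangencies in $\Do$, or $f$ has no symbolic extension.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[i)] All $C^{1,\omega}$ diffeomorphisms of $M$ have symbolic extensions if, and only if, $\omega$ is H\"older.
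\item[ii)] In $\mundo$, the interior of the set of maps with a symbolic extension is the set of maps far from tangencies.
\item[iii)] A $C^1$-generic diffeomorphism without aperiodic chain recurrence classes has a symbolic extension if, and only if, it is far from tangencies.
\end{itemize}
\end{corollary}

We do not know whether Theorem \ref{dini} holds in $\mundo$, nor whether its two alternatives exclude each other for Dini moduli. In $\mundo$ the only obstacle is the aperiodic classes, that is, those without periodic points. Theorem \ref{main} is false for them: the ones built in \cite{BDi1} have zero entropy and no dominated splitting. For \emph{principal} extensions, however, we obtain a complete $C^1$-generic criterion.

For an invariant bundle $E$ over a periodic orbit or an ergodic measure, let $\Delta_E^+$ and $\Delta_E^-$ be the sums of the absolute values of the positive and of the negative Lyapunov exponents in $E$. Put $\Delta_E=\min(\Delta_E^+,\Delta_E^-)$ and
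$$\Delta^*(f)=\lim_{N\to\infty}\ \sup\Delta_E(q).$$
The supremum runs over the periodic points $q$ of period at least $N$ and the invariant bundles $E$ over the orbit of $q$ that have no $N$-dominated splitting, with $\sup\emptyset=0$.

\begin{theorem}\label{tail}
For generic $f\in\mundo$ we have $h^*(f)=\Delta^*(f)$. In particular, $f$ has a principal symbolic extension if, and only if, $\Delta^*(f)=0$.
\end{theorem}

Buzzi, Crovisier and Fisher \cite{BCF} proved the corresponding formula for conservative diffeomorphisms, and the inequality $h^*\geq\Delta^*$ comes from their main theorem.

Section \ref{defs} collects definitions and known results. In Section \ref{horse} we build horseshoes by $C^{1,\omega}$-small perturbations, and in Section \ref{localsec} we deduce Theorem \ref{tang}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{mainsec}. Section \ref{dinisec} treats Dini moduli, and Section \ref{tailsec} the tail entropy.

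\section{Definitions}\label{defs}

The \emph{index} of a hyperbolic periodic point $p$ is its stable dimension, $O(p)$ is its orbit, and $p_g$ is its continuation. Two such points are \emph{related} if the stable manifold of each orbit meets the unstable manifold of the other transversally. The \emph{homoclinic class} $H(p,f)$ is the closure of the set of periodic points related to $p$. It is \emph{trivial} if it equals $O(p)$. ``Smooth'' means $C^\infty$.

\subsection{Domination}
An invariant splitting $E\oplus F$ of an invariant bundle is \emph{$N$-dominated} if $|Df^nu|\le|Df^nv|/2$ for all $n\geq N$ and all unit vectors $u\in E(x)$, $v\in F(x)$. It is \emph{dominated} if this holds for some $N$, and its \emph{index} is $\dim E$.

We use the following facts from \cite[Appendix B]{BDV}. The dominated splittings of a compact invariant set are all obtained by grouping the bundles of a finest one. They extend to the maximal invariant set in a neighborhood, for all nearby diffeomorphisms. For fixed $N$, $N$-domination passes to Hausdorff limits.

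\subsection{Hyperbolicity}
A \emph{horseshoe} is an infinite, totally disconnected, transitive, locally maximal hyperbolic set. It is related to $p$ if its periodic points are. Finitely many horseshoes and periodic orbits related to $p$ lie in a common transitive hyperbolic set. A transitive hyperbolic set $\La$ has a \emph{tangency} if $W^u(x)$ and $W^s(x')$ meet non-transversally for some $x,x'\in\La$. For $\La=O(p)$ this is a homoclinic tangency of $p$.

\subsection{The spaces $\Do$}
In a finite atlas, the $C^{1,\omega}$ norm is the $C^1$ norm plus $\sup\|Du(x)-Du(y)\|/\omega(|x-y|)$. The space $\Do$ is separable and completely metrizable. Concavity gives $\min(1,t/\ell)\le\omega(t)/\omega(\ell)$. Hence, for $0<\ell\le1$,
\begin{equation}\label{interp}
\|u\|_{C^1}\le\kappa\ \text{ and }\ \|u\|_{C^2}\le\kappa/\ell\quad\Longrightarrow\quad\|u\|_{C^{1,\omega}}\le C\kappa/\omega(\ell).
\end{equation}

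From now on $\omega$ is not H\"older. Then $\ell/\omega(\ell)\to0$, so a $C^2$-bounded sequence of smooth maps that converges in $C^1$ also converges in $C^{1,\omega}$. As in little H\"older spaces, this fact and the density of smooth maps make composition and inversion continuous in $\Do$.

\subsection{Genericity}
A property is \emph{generic} if it holds on a residual set. The following hold for generic $f\in\mundo$, and also for $f^{-1}$. Here $H=H(p,f)$ is any non-trivial class and $i$ is the index of $p$.
\begin{itemize}
\item[(G1)] All periodic points are hyperbolic, and the chain recurrence class of a periodic point is its homoclinic class \cite{BC}. The indices of the periodic points of $H$ form an interval \cite{ABCDW}.
\item[(G2)] Let $T_HM=E\oplus F$ be dominated. If $\dim E$ is less than the smallest index in $H$, then $E$ is contracted. If $\dim E=i$ and $E$ is not contracted, then there are periodic points related to $p$ whose largest negative exponent is arbitrarily close to $0$ \cite{W}.
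\item[(G3)] If $i\geq2$, if there are periodic points as in the last sentence, and if $H$ has no dominated splitting of index $i-1$, then $H$ contains a periodic point of index $i-1$. See \cite[Propositions 7.1 and 8.1]{BCDG} and \cite[Sections 2 and 3]{CCGWY}.
\item[(G4)] If $H$ has periodic points of different indices and no dominated splitting of index $i$, then $p$ lies in a transitive hyperbolic set whose continuation has a tangency for every $g$ that is $C^1$-close to $f$ \cite{BDi2}.
\item[(G5)] For each ergodic measure $\nu$ there are periodic orbits whose measures, supports and Lyapunov exponents converge to those of $\nu$ \cite{ABC}.
\end{itemize}

\subsection{Measures and exponents}
For a saddle $q$, let $\mu_q$ be the invariant probability on $O(q)$, and $\chi(q)$ the smallest absolute value of its Lyapunov exponents.

If a system has a symbolic extension, so do its subsystems. Moreover, its entropy function $\mu\mapsto h(\mu)$ is a difference of bounded upper semicontinuous functions \cite{BD}. Thus \emph{the restriction of $h$ to any non-empty compact set of invariant measures has a continuity point}. This criterion is the one used in \cite{AACS}, where it is credited to Burguet.

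\section{Strong horseshoes}\label{horse}

\begin{definition}
A horseshoe of $g$ is \emph{$c$-strong} if its entropy is larger than $c$ and, for some $k\ge1$, both $\|Dg^k|_{E^s}\|$ and $\|Dg^{-k}|_{E^u}\|$ are smaller than $e^{-ck}$ on it.
\end{definition}

This property persists under continuation. The periodic points of such a horseshoe satisfy $\chi>c$.

\begin{proposition}\label{snake}
Let $g$ be smooth and let $p$ be a saddle with a homoclinic tangency. Let $q$ be related to $p$, with $\chi(q)>c>0$, and let $W$ be an open set of probability measures containing $\mu_q$. Arbitrarily close to $g$ in $\Do$ there is a smooth map for which $q$ has a homoclinic tangency and is related to a $c$-strong horseshoe whose invariant measures all lie in $W$.
\end{proposition}

The perturbation is the oscillation introduced by Newhouse \cite{N1} and used in \cite{DN,AACS}. We take its slope to be a small power of its wavelength, and we make all its branches affine with the same linear part. The exponents can then be read from one matrix, with no hypothesis on the eigenvalues of $q$. We begin with a standard way of moving tangencies.

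\begin{lemma}\label{transfer}
Let $\La$ be a transitive hyperbolic set of $f\in\mundo$ with a tangency, let $q,q'\in\La$ be periodic, and let $g_n\to f$ in $C^1$. There are diffeomorphisms $h_n\to\mathrm{id}$ in $C^\infty$, supported in a fixed closed ball disjoint from $\La$, with the following property. For $g_n\circ h_n$ and large $n$, the continuations of $W^u(O(q))$ and $W^s(O(q'))$ meet at a point where they have exactly one common tangent direction.
\end{lemma}

\begin{proof}
A point of tangency $z$ is not in $\La$, and it is isolated in the compact set $\Gamma$ formed by $\La$ and the orbit of $z$. Take a closed ball $B$ around $z$ with $B\cap\Gamma=\{z\}$.

By transitivity and shadowing, every local unstable manifold of $\La$ is a $C^1$ limit of discs of $W^u(O(q))$ whose backward iterates stay close to it and to its backward iterates, or to $\La$. The same holds for stable manifolds. Compact parts of invariant manifolds depend continuously on the map. So, for $g_n$, there are points $z_n^u\in W^u(O(q))$ and $z_n^s\in W^s(O(q'))$ tending to $z$, whose tangent spaces tend to those of the two manifolds tangent at $z$. Moreover the strictly negative orbit of $z^u_n$ and the strictly positive orbit of $z_n^s$ avoid $B$.

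Let $h_n$ be supported in $B$ and equal, near $z$, to an affine map close to the identity. We choose this map to send $z_n^u$ to $z_n^s$, and the first tangent space to a space meeting the second in a line.
\end{proof}

\subsection{Proof of Proposition \ref{snake}}

\emph{Step 1: a flat tangency.} Let $\pi$ be the period of $q$. Cutting off the nonlinear terms of $g$ in small charts along $O(q)$ is $C^2$-bounded and $C^1$-small. By Lemma \ref{transfer} we may therefore assume that $g^\pi$ is a linear map $L$ in a chart around $q=0$, and that $q$ has a homoclinic tangency with one common direction.

Write $\R^d=E^s\oplus E^u$, with projections $P^s,P^u$. Choose a norm and $\theta<e^{-c\pi}$ such that $\|L|_{E^s}\|\le\theta$ and $\|L^{-1}|_{E^u}\|\le\theta$. The orbit of tangency contains points $a\in E^u$ and $b=g^m(a)\in E^s$ close to $0$. Put $T=Dg^m(a)$ and
$$Z=\{0\}\cup\{L^ib:i\geq0\}\cup\{L^{-i}a:i\geq1\}.$$
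After cutting off the nonlinear terms of $g^m$ near $a$, we have
$$g^m(a+w)=b+Tw\qquad\text{for }|w|\le4r,$$
while $g^\pi=L$ on a neighborhood $V$ of $Z$. We may decrease $r$ while keeping $V$ fixed. In particular we may assume that $B=\{a+w:|w|\le4r\}$ is disjoint from $g^i(B)$ for $0<i<m$, and from $g^i(V)$ for $0\le i<\pi$.

The kernel of $D_0=P^uT|_{E^u}$ is spanned by a unit vector $e$. Choose $e'\in E^u\setminus D_0E^u$ and a linear form $y$ of norm one with $y(e)=1$. Below, constants may depend on all these data.

\emph{Step 2: the perturbation.} Let $\psi$ be smooth and $1$-periodic, with $\psi(t)=t$ for $|t|\le1/3$. Let $\beta$ be a bump function equal to $1$ for $|w|\le2r$ and to $0$ for $|w|\geq3r$. For small $\kappa,\ell>0$ put
$$S(a+w)=a+w+\kappa\ell\,\beta(w)\,\psi\big(y(w)/\ell\big)\,T^{-1}e',\qquad \hat g=g\circ S.$$
By \eqref{interp}, the distance from $\hat g$ to $g$ in $\Do$ is $O(\kappa/\omega(\ell))$. The point $a+\frac72re$ is still a homoclinic tangency of $q$.

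For integers $0\le j\le r/\ell$ let $a_j=a+j\ell e\in E^u$ and $b_j=b+j\ell Te\in E^s$. Then
$$\hat g^m(a_j+w)=b_j+T_\kappa w\quad\text{for }|w|\le\ell/4,\qquad\text{where }T_\kappa w=Tw+\kappa y(w)e'.$$
The determinant of $P^uT_\kappa|_{E^u}$ is an affine function of $\kappa$, and it vanishes only at $\kappa=0$. So $w\mapsto(P^sw,P^uT_\kappa w)$ has an inverse $\Phi$ of norm $O(1/\kappa)$.

\emph{Step 3: the horseshoe.} Given $n$ and an itinerary $(j_k)_{k\in\Z}$, consider the equations
\begin{equation}\label{orbit}
L^n(b_{j_k}+T_\kappa w_k)=a_{j_{k+1}}+w_{k+1},\qquad k\in\Z.
\end{equation}
Separating stable and unstable components, they become
\begin{equation}\label{cross}
w_k=\Phi\Big(L^n\big(b_{j_{k-1}}+P^sT_\kappa w_{k-1}\big),\ L^{-n}\big(a_{j_{k+1}}+P^uw_{k+1}\big)\Big).
\end{equation}
The right side is an affine map of the space of bounded sequences, real or complex. Its constant term and its Lipschitz constant are at most $C_1\theta^n/\kappa$. Assume that
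\begin{equation}\label{choice}
C_1\theta^n/\kappa\le\ell/10.
\end{equation}
Then there is a unique bounded solution. It satisfies $|w_k|<\ell/5$, and $w_0$ depends continuously on the itinerary.

For $0\le i<n$, the point $L^i(b_{j_k}+T_\kappa w_k)$ has stable component $L^i(b+O(r))$ and unstable component $L^{i-n}(a+O(r))$. It is thus within $O(r+\theta^{n/2})$ of $Z$, and lies in $V$. So the solutions of \eqref{orbit} are true orbits of $\hat g^\tau$, where $\tau=m+n\pi$. The points $a_{j_0}+w_0$ form a compact set $\La_0$ on which $\hat g^\tau$ is conjugate to a full shift on at least $r/\ell$ symbols. By uniqueness, $\La_0$ is locally maximal. Near $\La_0$ the derivative of $\hat g^\tau$ is the constant matrix $A=L^nT_\kappa$.

If $Av=\zeta v$, then $w_k=\zeta^kv$ solves the homogeneous form of \eqref{cross}. Hence
\begin{equation}\label{eigen}
\max(|\zeta|,|\zeta|^{-1})\geq10/\ell\qquad\text{for every eigenvalue $\zeta$ of $A$.}
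\end{equation}
So the union $\La$ of the iterates of $\La_0$ is a horseshoe.

\emph{Step 4: the homoclinic relation.} Let $o\in\La_0$ have itinerary $j\equiv0$. Solve \eqref{cross} with this itinerary for $k\geq0$ only, replacing the first argument of $\Phi$ by $0$ when $k=0$. The same contraction gives a point $a+w_0\in E^u$ whose forward orbit stays in the branch of $o$. It belongs to $W^u(q)\cap W^s(o)$. Uniqueness for the homogeneous problem says that $E^u\cap E^s(A)=0$.

Next solve \eqref{cross} for $k\le0$, replacing the second argument by $0$ when $k=0$. This gives a point of $W^u(o)$ that $\hat g^m$ sends into $E^s$, and shows that $T_\kappa^{-1}E^s\cap E^u(A)=0$. Counting dimensions, $o$ has the index of $q$ and both intersections are transverse.

\emph{Step 5: the parameters.} Fix $\alpha>0$ with $\log(1/\theta)>(1+\alpha)c\pi$. Put $\kappa=\ell^\alpha$, and let $n$ be the least integer satisfying \eqref{choice}. Since $\omega$ is not H\"older, $\ell^\alpha/\omega(\ell)\to0$ along some sequence $\ell\to0$. Along this sequence $\hat g\to g$ in $\Do$, and
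$$\frac{\log(1/\ell)}{\tau}\longrightarrow\frac{\log(1/\theta)}{(1+\alpha)\pi}>c.$$
The entropy of $\La$ is at least $\log(r/\ell)/\tau$. With \eqref{eigen}, this shows that $\La$ is eventually $c$-strong.

Finally, orbits in $\La$ spend a bounded number of every $\tau$ iterates outside any given neighborhood of $O(q)$. So all invariant measures of $\La$ tend to $\mu_q$, and eventually lie in $W$. \qed

\section{A local version of the main theorem}\label{localsec}

Let $\mathcal O\subset\Do$ be an open set on which a saddle $p$ has a continuation with $\chi(p_g)>c$, for some fixed $c>0$. Let $\ST(p)$ be the closure in $\mathcal O$ of the set of smooth $g$ for which $p_g$ has a homoclinic tangency. It is a Baire space. By Lemma \ref{transfer}, it contains every $g\in\mathcal O$ for which $p_g$ lies in a transitive hyperbolic set with a tangency.

\begin{proposition}\label{local}
For $g$ in a residual subset of $\ST(p)$, the restriction $g|_{H(p_g,g)}$ has no symbolic extension.
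\end{proposition}

\begin{proof}
Let $W$ run over a countable base of the space of probability measures on $M$. Let $\mathcal A_W$ be the set of $g\in\ST(p)$ having a saddle $q$ related to $p_g$ with $\chi(q)>c$ and $\mu_q\in W$. Let $\mathcal B_W$ be the set of $g\in\ST(p)$ having a $c$-strong horseshoe related to $p_g$ whose invariant measures lie in $W$. Both sets are open in $\ST(p)$, and Proposition \ref{snake} gives $\mathcal A_W\subset\overline{\mathcal B_W}$. So $\mathcal A_W\setminus\mathcal B_W$ is nowhere dense in $\ST(p)$.

Take $g$ outside all these differences. Let $K$ be the closure of the set of measures $\mu_q$ with $q$ related to $p_g$ and $\chi(q)>c$. It is a non-empty compact set of measures on $H(p_g,g)$.

If $W$ meets $K$, then $W\cap K$ contains a periodic measure, which has zero entropy. Also $g\in\mathcal A_W$, hence $g\in\mathcal B_W$. The corresponding horseshoe carries a measure of entropy larger than $c$. This measure is a limit of periodic measures of the horseshoe \cite{S}, so it belongs to $W\cap K$. Thus $h|_K$ has no continuity point.
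\end{proof}

\begin{proof}[Proof of Theorem \ref{tang}]
In i) we have $f\in\ST(p)$, and a residual subset of $\ST(p)$ is dense in it. For ii), countably many choices of $(\mathcal O,p,c)$ cover all pairs formed by a map and one of its saddles. For each choice, the exceptional set of Proposition \ref{local} is meager in $\ST(p)$, hence in $\Do$. If $f$ avoids all these sets and is a limit of maps with a tangency of $p$, then $f\in\ST(p)$ and the proposition applies.
\end{proof}

\section{Symbolic extensions versus partial hyperbolicity}\label{mainsec}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ satisfy (G1)--(G4), and Theorem \ref{tang} ii) for constant $\omega$.

Suppose that $H$ has a good decomposition. A trivial class is hyperbolic, so assume that $H$ is non-trivial. Let $s$ be its smallest index, and $E\oplus F$ its dominated splitting of index $s$. We claim that $E$ is contracted, or is the dominated sum of a contracted bundle and a line bundle. This is clear if $s=1$. If $s\ge2$ and $E$ is not contracted, then (G2), (G3) and the minimality of $s$ give a dominated splitting of index $s-1$. Its first bundle is contracted by (G2), which proves the claim. The same argument for $f^{-1}$ treats the largest index, and we obtain the splitting in a).

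This splitting extends to the maximal invariant set of every nearby $g$ in a compact neighborhood $U$ of $H$. By \cite{DFPV}, $g$ is $h$-expansive on that set. The set contains $H(p_g,g)$, by (G1) and the upper semicontinuity of chain recurrence classes. So a) holds.

Suppose now that $H$ has no good decomposition. By (G1), $H=H(q,f)$ for a saddle $q$ such that $H$ has no dominated splitting of the index of $q$. For a non-trivial class with this property, Gourmelon \cite{G} proved that $q$ acquires a homoclinic tangency under arbitrarily small $C^1$ perturbations. Hence $f|_H$ has no symbolic extension.

By Lemma \ref{transfer} these perturbations can be taken smooth. Theorem \ref{tang} i), applied to them, gives the required maps $g\in\Do$. For the last assertion of b), Proposition \ref{local} shows that it suffices to find interior points of $\ST(q)\subset\Do$ that are $C^1$-close to $f$. They are given by (G4) if $H$ has two indices, and by Proposition \ref{persist} below if $\omega$ is Dini. Finally, a) and b) are incompatible.
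\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every $M$ carries smooth diffeomorphisms with a homoclinic tangency. So i) follows from Theorem \ref{tang} and \cite{LY}. Likewise ii) follows from Theorem \ref{tang} and \cite{LVY}.

In iii), one implication is \cite{LVY}. For the other, let $g_n\to f$ have homoclinic tangencies. Along a subsequence, the closures of the orbits of tangency converge to a subset of a chain recurrence class of $f$. By hypothesis this is a homoclinic class. In case a), these closures would have a dominated splitting of the index of their saddle for large $n$, which a tangency forbids. So the class is in case b).
\end{proof}

\section{The Dini case}\label{dinisec}

In this section $\omega$ is Dini, so that $\sum_i\omega(\theta^i)<\infty$ for every $0<\theta<1$.

\begin{proposition}\label{persist}
The interior of $\ST(p)$ in $\Do$ is dense in $\ST(p)$.
\end{proposition}

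In the $C^2$ topology, persistence of tangencies is due to Newhouse \cite{N2} on surfaces, and to Palis--Viana \cite{PV} and Romero \cite{R} in higher dimension. We need open sets for a weaker topology, and the mechanism fails in $C^1$ by Moreira's theorem \cite{Mo}. We follow Newhouse's plan of intersecting a fixed Cantor set with a very thick one. The final induction is a simple instance of the recurrent compact sets of \cite{MY}.

\begin{proof}[Proof of Theorem \ref{dini}]
Let $\mathcal V$ be the union of the interiors of all the sets $\ST(p)$. By Proposition \ref{persist}, every map that is not far from tangencies lies in $\overline{\mathcal V}$. A generic map is not in the boundary of $\mathcal V$, so Theorem \ref{tang} ii) concludes.
\end{proof}

\subsection{Distortion}
An \emph{affine horseshoe} of a smooth map $g$ is a set $\La^+\sqcup\La^-$ in a chart, invariant under an iterate $G$ of $g$ and coded by the full shift on $\{+1,-1\}$, such that $G(w)=Aw+c_\pm$ near $\La^\pm$. Here $A$ is a hyperbolic matrix, with splitting $E^s\oplus E^u$.

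We say that it has \emph{stable ratio} $\lambda$ if two conditions hold. First, $\lambda$ is a simple real eigenvalue of $A|_{E^s}$, larger in modulus than the others. Second, $c_+-c_-$ has a non-zero spectral component along the corresponding eigenvector $e_s$. The \emph{unstable ratio} and the vector $e_u$ are defined in the same way from $G^{-1}$.

Put the origin at the fixed point in $\La^+$. Let $g'$ be close to $g$, and let $\alpha=(\alpha_0,\alpha_1,\dots)$ be a backward itinerary that begins with many symbols $+1$. The corresponding local unstable manifold of $g'$ is the graph of a $C^1$-small map $\gamma_\alpha$, from a fixed small ball of $E^u$ to $E^s$. Put
$$X(\alpha)=(1-|\lambda|)\sum_{i\geq0}\alpha_i\lambda^i\in[-1,1].$$

\begin{lemma}\label{distortion}
Let the stable ratio be $\lambda$, and let $\eps>0$. If $g'$ is close enough to $g$ in $\Do$, then for every finite word $\wa$ beginning with enough symbols $+1$ there is a real number $S(\wa)\ne0$ such that
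$$\big|\gamma_{\wa\alpha}(v)-\gamma_{\wa\alpha'}(v)-S(\wa)\big(X(\alpha)-X(\alpha')\big)e_s\big|\le\eps|S(\wa)|$$
for all $\alpha,\alpha'$ and $v$.
\end{lemma}

\begin{proof}
Using bump functions, extend the two branches of the iterate of $g'$ to maps of $\R^d$ within $C^{1,\omega}$ distance $\eta$ of $w\mapsto Aw+c_\pm$. Here $\eta\to0$ as $g'\to g$.

Let $k$ be the length of $\wa$. For $0\le i\le k$, let $d_i$ be the difference at time $i-k$ between the orbits of the two points over $v$. Then $d_{i+1}=A_id_i$, where $A_i$ is the mean of the derivative of one branch along a segment. Put $A_i=A$ for all other $i\in\Z$. This sequence of matrices has an invariant dominated splitting that is $O(\eta)$-close to $E^{ss}\oplus\R e_s\oplus E^u$, where $E^{ss}$ corresponds to the other stable eigenvalues. Let $\lambda_i$ be the multipliers on the middle line, parametrized by its $e_s$-coordinate.

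The vector $d_0$ is bounded. Its $e_s$-coordinate is $C_0(X(\alpha)-X(\alpha'))+O(\eta)$, with $C_0\neq0$ fixed, because this holds without error for the affine maps. The strong stable component of $d_k$ is exponentially small in $k$ compared with $\lambda_0\cdots\lambda_{k-1}$. The unstable component of $d_k$ is $O(\eta|d_k|)$, since $d_k\in E^s$. This gives the required estimate with $C_0\lambda_0\cdots\lambda_{k-1}$ in place of $S(\wa)$.

It remains to see that this product hardly depends on $\alpha,\alpha',v$. Let $A'_i$ and $\lambda_i'$ come from another choice. The invariant bundles are obtained from uniformly contracting graph transforms, which are Lipschitz in the matrices. Therefore $\sum|\lambda_i-\lambda_i'|\le C\sum\|A_i-A_i'\|$. By hyperbolicity, all the orbits involved are within $C(\theta^i+\theta^{k-i})$ of each other at time $i-k$, for some $\theta<1$. Hence
$$\sum_i\|A_i-A'_i\|\le C\eta\sum_{i\geq0}\omega(\theta^i)=O(\eta).$$
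So the product changes by a factor $1+O(\eta)$, uniformly in $k$.
\end{proof}

\subsection{Proof of Proposition \ref{persist}}
Start from a smooth $g$ for which $p$ has a homoclinic tangency. We make finitely many smooth perturbations, each arbitrarily small in $\Do$ and supported away from the affine horseshoes already built.

By Proposition \ref{snake}, we may assume that $p$ is related to a horseshoe. Bezerra and Moreira \cite{BM} proved that, after a $C^r$-small perturbation, a horseshoe contains a periodic point $q$ whose eigenvalues are real and of distinct moduli. (For $d=2$ this is automatic.) Write them as $|\sigma_1|<\dots<|\sigma_d|$, and let $s$ be the index of $q$. Perturbing again, and passing to the inverse if necessary, we may assume that $|\sigma_s\sigma_{s+1}|<1$. By Lemma \ref{transfer} we may also assume that $q$ has a homoclinic tangency. We use the notation of Section \ref{horse}.

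\emph{Step 1: a thin horseshoe.} Make the perturbation $S$ with $\ell<r$ fixed and $\kappa$ very small, and keep only the symbols $j=0,1$. Near $a_0$ and $a_1$, replace $T_\kappa$ by one nearby matrix $T'$ whose principal minors, in an eigenbasis of $L$, are non-zero. For every large $n$, Steps 3 and 4 of Section \ref{horse} give an affine horseshoe $\La_1$ related to $q$, with $A=L^nT'$.

After normalization, each exterior power of $L^nT'$ converges to a matrix of rank one with non-zero trace. So for large $n$ the eigenvalues of $A$ are real and of distinct moduli. After a small translation of one branch, $\La_1$ has a stable ratio $\lambda$, with $|\lambda|<1/10$. The saddle $q$ still has a homoclinic tangency.

\emph{Step 2: a thick horseshoe.} We now build an affine horseshoe $\La_2$ related to $q$ whose unstable ratio $\rho$ satisfies
\begin{equation}\label{thick}
0<1-2\rho<|\lambda|/120.
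\end{equation}
Flatten the remaining tangency as in Section \ref{horse}, with new $a,b,T,r,e$. Put $\sigma=\sigma_{s+1}$, and let $e_c$ be its eigenvector. Write $E^u=\R e_c\oplus E^{uu}$, and let $y$ now denote the $e_c$-coordinate. After a small change of $T$ we have $y(e)\neq0$ and $e_c\notin D_0E^u$. Normalize $e$ by $y(e)=1$. Then
$$(x,y,v)=(P^sw,\ y(w),\ P^{uu}Tw)$$
are linear coordinates for $w$. The form $y(Tw)$ depends only on $(x,v)$, since it vanishes at $e=(0,1,0)$.

Given a smooth function $\Psi$, change the transition map for $|w|\le2r$ into
$$a+w\longmapsto b+Tw+\sigma^{-n}\big(y(a)+\Psi(y(w))\big)e_c,$$
and leave it unchanged for $|w|\geq3r$. For large $n$ this is $C^\infty$-small, and it preserves a tangency of $q$. A return from $a+w$ to $a+w_+$ in time $m+n\pi$ is now described by
$$x_+=L^n(b+P^sTw),\qquad y_+=\Psi(y)+\sigma^ny(Tw),\qquad v=L^{-n}P^{uu}(a+w_+).$$
Choose $\vartheta$ with $\max(|\sigma_s|,|\sigma_{s+2}|^{-1})<\vartheta<|\sigma|^{-1}$, omitting $\sigma_{s+2}$ if $s+1=d$. Rescale $(x,v)=\vartheta^n(\tilde x,\tilde v)$. The equations become
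\begin{equation}\label{limit}
\tilde x_+=o(1),\qquad y_+=\Psi(y)+o(1),\qquad\tilde v=o(1),
\end{equation}
where each $o(1)$ is an affine function of the rescaled variables whose coefficients tend to $0$ as $n\to\infty$.

Fix $\mu>2$ such that $1/\mu$ satisfies \eqref{thick}, and fix $t_0>0$ with $4t_0|e|<r$. Let $\Psi(y)=\mu y\mp(\mu-1)t_0$ near the intervals $\pm[(1-2/\mu)t_0,2t_0]$. At $t_1=\Psi(2t_0)\in(3t_0,4t_0)$ we require $\Psi(t_1)=-y(a)$ and $\Psi'(t_1)\neq0$.

For each itinerary through the two affine branches, \eqref{limit} is a contraction on bounded sequences, once its middle equation is solved for $y$. As in Section \ref{horse}, the solutions are true orbits, and they form an affine horseshoe $\La_2$. To find the eigenvalues of its linear part, put $w_+=\zeta w$ in the homogeneous form of \eqref{limit}. The determinant of this system tends to $\zeta^s(\zeta-\mu)$. So $s$ eigenvalues tend to $0$, one tends to $\mu$, and the others tend to infinity. After a small translation of one branch, $\La_2$ has an unstable ratio satisfying \eqref{thick}.

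To relate $\La_2$ to $q$, we again use one-sided sequences. For $k\geq0$ impose $\tilde x_0=0$, which means that the orbit starts in $W^u_{loc}(q)$. The limit problem has the solution $y_k\equiv t_0$. For $k\le0$ impose that the last transition lands in $E^s$, that is, $\tilde v_0=0$ and $\Psi(y_0)+o(1)=-y(a)$. The limit problem has a solution with $y_0=t_1$, $y_{-1}=2t_0$ and $y_k\to t_0$. In both cases the linearization is invertible on bounded sequences. So for large $n$ both solutions persist, and they give transverse heteroclinic orbits.

\emph{Step 3: measuring tangencies.} Let $o_i$ be the fixed point in $\La_i^+$. By Lemma \ref{transfer} we create a tangency, with one common direction, between the unstable manifold of $O(o_1)$ and the stable manifold of $O(o_2)$. All later changes are supported in a fixed ball around a point of this orbit, away from both horseshoes.

Work in the charts of the two horseshoes, with their splittings $E^s_i\oplus E^u_i$. Some iterate $\Theta$ of $g$ sends a point $z\in W^u_{loc}(o_1)$ of the orbit of tangency into $W^s_{loc}(o_2)$. The kernel of $D=P^uD\Theta(z)|_{E^u_1}$ is a line $\R e$. Let $\xi$ be a linear form on $E^u_2$ whose kernel is the image of $D$. After a small perturbation the tangency is quadratic, and
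\begin{equation}\label{nondeg}
\xi\big(P^uD\Theta(z)e_s\big)\neq0,\qquad\xi(e_u)\neq0.
\end{equation}

For $g'$ near $g$, let $\Theta'$ be the corresponding iterate. Let $\gamma_\alpha$ describe the unstable manifolds of $\La_1$ near $o_1$, and let $\gamma'_\beta$ describe the stable manifolds of $\La_2$ near $o_2$. Their intersections near $z$ are the zeros of
$$\mathcal E_{\alpha,\beta}(v)=P^u\Theta'(\gamma_\alpha(v),v)-\gamma'_\beta\big(P^s\Theta'(\gamma_\alpha(v),v)\big).$$
Write $v=z+te+v'$, with $v'$ in a complement of $\R e$ and $t$ in a small closed interval around $0$. Requiring $\mathcal E_{\alpha,\beta}(v)$ to lie in a fixed line transverse to $\ker\xi$ determines $v'$ as a $C^1$ function of $t$. Let $F_{\alpha,\beta}(t)=\xi(\mathcal E_{\alpha,\beta}(v))$. A common zero of $F_{\alpha,\beta}$ and its derivative is a tangency.

For $g$ and the two fixed points, $F$ has a strict extremum at $0$, say a maximum. So $\delta(\alpha,\beta)=\max_tF_{\alpha,\beta}(t)$ is attained at an interior point when $g'$ is close to $g$ and $\alpha,\beta$ begin with many symbols $+1$. It suffices to find a zero of the continuous function $\delta$.

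Given $\eps>0$, we shrink the domain so that $D\Theta'$ is $\eps$-close to $D\Theta(z)$, and we make the slopes of the graphs smaller than $\eps$. Since $\xi\circ D=0$, changing the two graphs by amounts $u$ and $u'$ changes $F(t)$ by
$$\xi\big(P^uD\Theta(z)u-u'\big)+O\big(\eps(|u|+|u'|)\big).$$
Apply Lemma \ref{distortion} to $\La_1$, and to $\La_2$ for the inverse map, and use \eqref{nondeg}. The resulting bounds are uniform in $t$, so they pass to the maximum. Thus, for words $\wa,\wb$ beginning with enough symbols $+1$, there are numbers $c$ and $S,U\neq0$ such that
\begin{equation}\label{model}
\delta(\wa\alpha,\wb\beta)=c+S\,X(\alpha)-U\,Y(\beta)+O\big(\eps(|S|+|U|)\big)\qquad\text{for all }\alpha,\beta.
\end{equation}
Here $Y(\beta)=(1-\rho)\sum\beta_i\rho^i$, and the implied constant does not depend on $\eps$, the words or $g'$. Since $X$ and $Y$ take both values $\pm1$, formula \eqref{model} determines $c,S,U$ up to the same error.

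\emph{Step 4: finding a zero.} Call $(\wa,\wb)$ \emph{linked} if
$$2|S|\le|U|\le6|S|\qquad\text{and}\qquad|c|\le|U|+|S|/10.$$
We claim that, for small $\eps$, both words of a linked pair can be prolonged to give a linked pair.

Choose $j=\pm1$ such that $c'=c+j(1-|\lambda|)S$ lies in $[-|U|,|U|]$. This is possible because $|\lambda|<1/10$. Every point of $[-1,1]$ is within $1-2\rho$ of the range of $Y$. So, by \eqref{thick}, there is $\beta$ with $|c'-UY(\beta)|\le|\lambda S|/20$. Since $1/\rho<2.2$, there is a bounded integer $k\geq1$ with
$$2.5\,|\lambda S|\le\rho^k|U|\le5.5\,|\lambda S|.$$
Prolong $\wa$ by $j$, and $\wb$ by the first $k$ symbols of $\beta$. By \eqref{model}, up to errors $O(\eps|S|)$, the new pair has parameters $\lambda S$, $\rho^kU$ and a constant of absolute value at most $\rho^k|U|+|\lambda S|/20$. The margins absorb the errors, and the claim follows.

Iterating the claim gives nested cylinders on which $\delta\to0$. So $\delta$ has a zero as soon as one linked pair exists.

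For $g$ itself, take $\wa$ and $\wb$ to consist of $k$ and $k'$ symbols $+1$. Then $S$ and $U$ are fixed multiples of $\lambda^k$ and $\rho^{k'}$, so there are arbitrarily large $k,k'$ with $2.5\le|U/S|\le5.5$. A translation of the transition map transverse to $\ker\xi$, whose size tends to $0$ as $k\to\infty$, makes $c=0$. The pair is now linked with a margin, hence linked for all $g'$ in an open subset of $\Do$.

For these $g'$, an unstable manifold of $\La_1$ is tangent to a stable manifold of $\La_2$. Both horseshoes are related to $p$, so $g'\in\ST(p)$. \qed

\section{Proof of Theorem \ref{tail}}\label{tailsec}

We need a relative form of Ruelle's inequality. Related bounds appear in \cite{LVY,BCF,CLY}. What matters here is that one scale works for all measures, and that the bound involves the exact exponents of the measure.

\begin{lemma}\label{ruelle}
Let $\La$ be a compact invariant set of $f\in\mundo$ with a dominated splitting $E_1\oplus\dots\oplus E_l$, $l\geq1$. There is $\eps>0$ such that
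$$h(\nu)-h(\nu,P)\le\max_i\Delta_{E_i}(\nu)$$
for every ergodic $\nu$ on $\La$ and every finite partition $P$ of diameter less than $\eps$.
\end{lemma}

\begin{proof}
For $0<i<l$ write $E=E_1\oplus\dots\oplus E_i$ and $F=E_{i+1}\oplus\dots\oplus E_l$, and let $m(\cdot)$ denote the conorm. In an adapted metric \cite{G2} we have $\|Df|_E\|\le e^{-2\gamma}m(Df|_F)$ for some $\gamma>0$.

Call $i$ \emph{expanding} if $\int\log m(Df|_F)\,d\nu\geq\gamma$. Otherwise $\int\log\|Df|_E\|\,d\nu<-\gamma$, and we call $i$ \emph{contracting}. Declare $l$ expanding, with $F=0$, and declare $0$ contracting. Let $i$ be the least expanding value, so that $i-1$ is contracting. The exponents in $E_j$ are then negative for $j<i$ and positive for $j>i$. We will show that $h(\nu)-h(\nu,P)\le\Delta^+_E(\nu)=\Delta^+_{E_i}(\nu)$. The same argument for $f^{-1}$ and $i-1$ gives the bound $\Delta^-_{E_i}(\nu)$.

Let $x$ be $\nu$-generic, let $x'$ have the same $P$-itinerary, and put $v_n=\exp^{-1}_{f^nx}(f^nx')$. Then $v_{n+1}=Df\,v_n+o(|v_n|)$, uniformly. Suppose that $|v_n^F|>|v^E_n|$ for some $n$. If $\eps$ is small, this inequality persists, and $|v^F_n|$ is multiplied by at least $e^{-\gamma/2}m(Df|_F)$ at each step. It then becomes unbounded, which is impossible.

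So $|v^F_n|\le|v_n^E|$ for all $n\ge0$. For each fixed $n$ this gives $|v_0^F|\le e^{-2\gamma n}|v_0^E|+o(|v_0|)$, and therefore $v_0^F=o(|v_0|)$. Thus, for fixed $k$,
\begin{equation}\label{flat}
v_k=Df^k(x)\,v_0^E+o(|v_0|),\qquad\text{uniformly in $x$ and $x'$.}
\end{equation}

Let $\mathcal B=\bigvee_{n\in\Z}f^{-n}P$. Take partitions $Q_r$ of diameter at most $r$ such that each ball of radius $r$ meets a bounded number of atoms. By \eqref{flat}, for small $r$ the set $f^k(Q_r(x)\cap\mathcal B(x))$ lies within $r$ of the image under $Df^k(x)$ of a ball of radius $Cr$ in $E(x)$. So it meets at most $C\max_{j\geq0}\|\wedge^jDf^k|_{E(x)}\|$ atoms of $Q_r$, with $C$ independent of $k$. Hence
\begin{align*}
k\big(h(\nu)-h(\nu,P)\big)=h_\nu(f^k\,|\,\mathcal B)&\le\limsup_{r\to0}H_\nu(f^{-k}Q_r\,|\,Q_r\vee\mathcal B)\\
&\le\log C+\int\log\max_{j\geq0}\|\wedge^jDf^k|_{E}\|\,d\nu.
\end{align*}
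Divide by $k$ and let $k\to\infty$.
\end{proof}

\emph{The upper bound.} Let $f$ satisfy (G1) and (G5), and let $0<a<h^*(f)$. Since $f$ has countably many periodic points, there are refining partitions $P_k$, with diameters tending to $0$, whose boundaries are null for all invariant measures \cite{K}. The tail variational principle \cite{D} says that
$$h^*(f)=\lim_k\,\sup_\nu\big(h(\nu)-h(\nu,P_k)\big).$$
By ergodic decomposition there are ergodic measures $\nu_k$ with $h(\nu_k)-h(\nu_k,P_k)>a$. We may assume that their supports converge to a compact invariant set $K$.

Extend the finest dominated splitting $E_1\oplus\dots\oplus E_l$ of $K$ to the maximal invariant set in a compact neighborhood. By Lemma \ref{ruelle}, along a subsequence $\Delta_{E_i}(\nu_k)>a$ for a fixed $i$. The $\nu_k$ are not periodic. So (G5) gives periodic points $q_k$, with periods tending to infinity, such that $O(q_k)\to K$ and $\Delta_{E_i}(q_k)>a$. For any $N$, the bundle $E_i$ has no $N$-dominated splitting over $O(q_k)$ when $k$ is large, since otherwise it would split over $K$. Therefore $\Delta^*(f)\geq a$.

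\emph{The lower bound.} The Main Theorem Revisited of \cite{BCF} states the following. Given a $C^1$-neighborhood $\mathcal U$ of $f$, there is $N$ such that, for every pair $(q,E)$ allowed at level $N$ in the definition of $\Delta^*(f)$, some $g\in\mathcal U$ has a horseshoe of entropy at least $\Delta_E(q)$. The horseshoe and the support of the perturbation can be taken arbitrarily close to $O(q)$.

Let $\mathcal W_{a,k}$ be the open set of maps having a horseshoe of entropy larger than $a$ that is made of cyclically permuted compact pieces of diameter less than $1/k$. If $0<a<\Delta^*(f)$, the statement above gives $f\in\overline{\mathcal W_{a,k}}$ for every $k$. A generic $f$ is not in the boundary of any $\mathcal W_{a,k}$ with $a$ rational. For such $a$ we get $h^*(f,1/k)>a$ for all $k$, and so $h^*(f)\geq\Delta^*(f)$. \qed

\end{document}
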